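# The spinodal phase is never created: strong convergence and relay hysteresis in forward–backward diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the viscous, fast-reaction and lattice regularizations of forward–backward diffusion with a smooth cubic-like nonlinearity, in any dimension. For all bounded measurable data with values in the two stable phases, we prove that the approximations are strongly precompact. Every limit stays in the stable phases, solves the equation in the sense of distributions, and changes phase according to a relay hysteresis operator. For arbitrary bounded data, the local fraction of the unstable phase is nonincreasing in time. A projection in the proof resembles that of Kuehn and Münch for fast–slow ODEs.

## 1. Introduction

### 1.1 The problem

Let $\phi\in C^2(\mathbb R)$ satisfy $\phi(\pm\infty)=\pm\infty$. Suppose that for some $a<b$,
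$$\phi'<0\text{ on }(a,b),\qquad \phi'>0\text{ outside }[a,b],\qquad \phi''(a)<0<\phi''(b).$$
The model case is $\phi(u)=u^3-u$. Put $B=\phi(a)$ and $A=\phi(b)$, so $A<B$. Define $a_*<a$ and $b^*>b$ by $\phi(a_*)=A$ and $\phi(b^*)=B$. The half-lines $(-\infty,a)$ and $(b,\infty)$ are the *stable phases*, and $(a,b)$ is the unstable, or *spinodal*, phase.

The equation $u_t=\Delta\phi(u)$ is ill posed. We consider two families of well-posed problems.

**(V)** Here $\Omega\subset\mathbb R^n$ is a bounded smooth domain, $\kappa\ge0$ is fixed, and
$$\varepsilon\,\partial_tu^\varepsilon=v^\varepsilon-\phi(u^\varepsilon),\qquad \partial_t(u^\varepsilon+\kappa v^\varepsilon)=\Delta v^\varepsilon,$$
with homogeneous Neumann conditions for $v^\varepsilon$. For $\kappa=0$ this is the viscous equation $u_t=\Delta(\phi(u)+\varepsilon u_t)$ of Novick-Cohen and Pego [NP]. For $\kappa=1$ it is the fast-reaction system of Perthame and Skrzeczkowski [PS]. If $\kappa>0$, we take $v^\varepsilon(0)=\phi(u^\varepsilon(0))$.

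**(L)** Here $\Omega=(0,1)^n$ with periodic conditions, $1/\varepsilon\in\mathbb N$, and $u^\varepsilon$ is constant on the cells of the $\varepsilon$-lattice. It solves $\partial_tu^\varepsilon=\Delta_\varepsilon v^\varepsilon$, where $v^\varepsilon=\phi(u^\varepsilon)$ and $\Delta_\varepsilon$ is the nearest-neighbour Laplacian. We set $\kappa=0$.

In both cases we assume that $u^\varepsilon(0)$ is bounded in $L^\infty$ and converges in $L^1$ to $u_0$.

Suppose that $u_0$ takes values in the stable phases. Does the limit $\varepsilon\to0$ stay in those phases and solve the equation? Points swept by a moving interface must cross the spinodal interval, where perturbations grow at rate $1/\varepsilon$. An interface could therefore leave unstable material or a fine mixture of phases behind it.

### 1.2 Previous results

**General data.** Under a nondegeneracy condition on $\phi$, Plotnikov [P1] proved that along a subsequence $v^\varepsilon$ converges strongly, and that the Young measure of $u^\varepsilon$ is a combination of three Dirac masses, one on each branch of $\phi$. The limit is a measure-valued entropy solution. The weights are locally BV in time, and each stable weight is nondecreasing while $v$ stays strictly away from the corresponding threshold ([P1, P2]; see [T2, §2]). These statements leave open what happens at the thresholds. The paper [P2] also obtains entropy solutions with hysteresis for $n\le3$ and stable-phase data with $\phi(u_0)\in H^1$.

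The three-mass structure was extended to the fast-reaction system in [PS]. Skrzeczkowski [Sk] weakened the nondegeneracy condition, which for $\kappa=0$ fails for $u^3-u$. One of his theorems takes as a hypothesis that the unstable phase is absent, as observed numerically. Even then, a mixture of the two stable phases remains possible.

**Interfaces.** Evans and Portilheiro [EP] derived the hysteretic interface law, assuming a two-phase limit with a regular interface. Two-phase solutions have been constructed in one dimension with a single interface [MTT, T1]. In that setting they have been obtained as viscous limits for restricted classes of data [Sm, ST]. Helmers and Herrmann [HH1, HH2] proved the lattice limit with a moving interface, for piecewise linear $\phi$ and one-dimensional single-interface data.

**The open question.** Terracina [T2, §2], working with piecewise linear $\phi$, asks whether general stable-phase data give distributional solutions. Herrmann and Janßen [HJ, §1] describe the vanishing viscosity limit as not completely understood. They identify the fluctuations produced near moving interfaces as the main obstacle.

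### 1.3 New results

**Theorem 1.** Let $n\ge1$ and suppose $u_0\notin[a,b]$ a.e. For (V) and for (L), every sequence $\varepsilon\to0$ has a subsequence along which
$$u^\varepsilon\to u,\qquad v^\varepsilon\to v=\phi(u)\qquad\text{strongly in }L^1(\Omega\times(0,T))\text{ for all }T.$$
Every such limit has the following properties.

1. We have $u\notin[a,b]$ a.e. The function $u$ is a global weak solution of $\partial_t(u+\kappa\phi(u))=\Delta\phi(u)$ with datum $u_0$, and it satisfies the entropy inequalities (2) below.
2. Let $\chi=1_{\{u>b\}}$. Then $\partial_t\chi$ is a finite measure on $\Omega\times(0,\infty)$. In particular, almost every point changes phase only finitely often.
3. The phase $\chi(x,\cdot)$ is the output of the relay with thresholds $A,B$ and input $v(x,\cdot)$. Precisely, put
$$t_+=\operatorname{ess\,sup}\{\tau<t:v(x,\tau)>B\},\qquad t_-=\operatorname{ess\,sup}\{\tau<t:v(x,\tau)<A\},$$
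with value $0$ for a null set. For a.e. $(x,t)$ one of the following three cases occurs:
$$\chi(x,t)=\begin{cases}1,&t_+>t_-,\\ 0,&t_->t_+,\\ 1_{\{u_0(x)>b\}},&t_+=t_-=0.\end{cases}$$

No assumption is made on the amplitude of the data, on the geometry of the phases, or on the direction in which interfaces move. Plotnikov's nondegeneracy condition is not needed.

For arbitrary $u_0$, fix a subsequence along which $u^\varepsilon$ generates a Young measure $\nu=\nu_{x,t}$. Define
$$X=\nu((a,\infty))+\tfrac12\nu(\{a\}),\qquad Y=\nu((-\infty,b))+\tfrac12\nu(\{b\}).$$
Then $X+Y-1=\nu((a,b))+\frac12\nu(\{a,b\})$ is the spinodal fraction. Also, $\min\{X,Y\}=0$ exactly when $\nu$ is carried by a single stable phase.

**Theorem 2.** Let $u_0\in L^\infty(\Omega)$ be arbitrary.

1. Let $\Theta(X,Y)$ be either $\min\{X,Y\}$ or $(X+Y-1)_+$. For all $s<t$ outside a null set of times,
$$\Theta(X,Y)(\cdot,t)\le\Theta(X,Y)(\cdot,s)\quad\text{a.e. in }\Omega.$$
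2. Almost everywhere on $\{u_0\notin[a,b]\}\times(0,\infty)$, the measure $\nu$ is a Dirac mass outside $[a,b]$.

We do not prove uniqueness of the limit, so convergence is along subsequences. The proof uses the smoothness of $\phi$ at $a$ and $b$, and does not cover piecewise linear $\phi$.

### 1.4 The method

Kuehn and Münch [KM] derive a hysteresis operator from a planar fast–slow system without normal hyperbolicity. They estimate the projection $\min\{\max\{x,F_-\},F_+\}$ of the fast variable $x$, and control the remainder through a sign condition. They then identify the limit separately near each threshold.

A projection of similar form appears in our proof, sending the fast variable $u$ onto an interval of width comparable to $\delta$ around the fold $a$. On that interval $\phi$ varies by only $\delta^2$. An entropy inequality then shows that mass can cross the fold upwards only if $(v-B)_+$ is not extremely small nearby (§3). This is related to the retention of positivity for the porous medium equation.

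A multiscale estimate shows that $(v-B)_+$ is extremely small near most points of its zero set (§4). So material that crosses the first fold also completes the transition. In §5 we show that the two thresholds can be treated one at a time.

**Conventions.** We write $\overline F=\int F\,d\nu$, and set
$$v=\overline\phi,\qquad h_+=(v-B)_+,\qquad h_-=(A-v)_+,\qquad W(z)=z+\kappa\phi(z).$$
The substitution $u\mapsto-u$, $\phi(z)\mapsto-\phi(-z)$ exchanges the two folds, $h_+$ with $h_-$, and $X$ with $Y$. We refer to it as *symmetry*. Constants $c,C>0$ may depend on $\Omega,\phi,\kappa$, the bound on the data, and a time horizon $T$.

## 2. Entropy inequalities

The entropies below are those of [NP, P1, PS], and the compensated compactness argument follows [P1]. For convex $\eta$, let $G_\eta$ be a primitive of $\eta'\circ\phi$, and put $E_\eta=G_\eta+\kappa\,\eta\circ\phi$. If $\eta\in C^{1,1}_{\rm loc}$, the chain rule gives
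$$\partial_t\big[G_\eta(u^\varepsilon)+\kappa\eta(v^\varepsilon)\big]=\Delta\eta(v^\varepsilon)-\mu_\eta^\varepsilon, \tag{1}$$
with $\Delta_\varepsilon$ in place of $\Delta$ for (L). The dissipation $\mu^\varepsilon_\eta$ is nonnegative. For (V) it equals
$$\eta''(v^\varepsilon)|\nabla v^\varepsilon|^2+\varepsilon^{-1}\big(\eta'(v^\varepsilon)-\eta'(\phi(u^\varepsilon))\big)\big(v^\varepsilon-\phi(u^\varepsilon)\big).$$
For (L) it is the following sum over the $2n$ neighbours $y$ of $x$:
$$\varepsilon^{-2}\sum_y\big[\eta(v^\varepsilon(y))-\eta(v^\varepsilon(x))-\eta'(v^\varepsilon(x))(v^\varepsilon(y)-v^\varepsilon(x))\big].$$

Local solutions exist by the usual fixed-point argument in $L^\infty$. Take $\eta=\operatorname{dist}(\cdot,I)^2$, where the compact interval $I$ contains $[A,B]$ and all values of $\phi(u^\varepsilon(0))$. Integrating (1) shows that $\phi(u^\varepsilon)$ and $v^\varepsilon$ stay in $I$. (For (V) with $\kappa=0$, the bound on $v^\varepsilon$ follows from the elliptic maximum principle.) Hence solutions are global and uniformly bounded.

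By (1), the total mass of $\mu_\eta^\varepsilon$ on $\Omega\times(0,\infty)$ is bounded in terms of $\sup_I|\eta'|$. The choice $\eta(y)=y^2/2$ gives $v^\varepsilon-\phi(u^\varepsilon)\to0$ in $L^2$. It also bounds the gradient, or discrete gradient, of $v^\varepsilon$ in $L^2(\Omega\times(0,\infty))$.

**Lemma 3.**

(a) We have $\nabla v\in L^2(\Omega\times(0,\infty))$ and $\partial_t\overline W=\Delta v$. For every convex $\eta$ there is a finite measure $\mu_\eta$ on $\Omega\times(0,\infty)$ such that
$$\partial_t\overline{E_\eta}=\Delta\overline{\eta(\phi)}-\mu_\eta,\qquad\mu_\eta\ge0. \tag{2}$$

(b) For convex $\eta\in C^{1,1}_{\rm loc}$, almost everywhere,
$$\iint(E_\eta(z)-E_\eta(z'))(\phi(z)-\phi(z'))\,d\nu(z)\,d\nu(z')=0. \tag{3}$$
Consequently, almost everywhere,
$$\nu\text{ is a Dirac mass outside }[a_*,b^*],\quad\text{or}\quad\operatorname{supp}\nu\subset[a_*,b^*]. \tag{4}$$

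(c) There is a set $\mathcal T\subset(0,\infty)$ of full measure such that (4) holds a.e. in $\Omega$ at each time in $\mathcal T$, and the following estimates hold for $t\in\mathcal T$.

If $s\in\mathcal T\cup\{0\}$, $s<t$ and $0\le\zeta\in C_c^\infty(\Omega)$, then, with $\nu_{x,0}=\delta_{u_0(x)}$,
$$\int\overline{E_\eta}(t)\zeta\le\int\overline{E_\eta}(s)\zeta+\int_s^t\!\!\int\overline{\eta(\phi)}\,\Delta\zeta. \tag{5}$$
If $0\le s<t$, $h=h_\pm$, $\xi(x)$ is Lipschitz with compact support in $\Omega$, and $w(\tau)\ge0$ is Lipschitz and nondecreasing, then
$$w(t)\int h(t)^2\xi^2+\int_s^t\!\!\int|\nabla h|^2\xi^2w\le Cw(s)\int\xi^2+C\int_s^t\!\!\int h^2\big(w|\nabla\xi|^2+w'\xi^2\big). \tag{6}$$
The constant in (6) does not depend on $T$.

*Proof.* (a) Pass to the limit in (1). For nonsmooth $\eta$, mollify. The corresponding $E_\eta$ converge locally uniformly because the level sets of $\phi$ are finite.

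(b) Let $e^\varepsilon$ be the bracket in (1), let $\varrho_r$ be a spatial mollifier, and let $\psi$ be a test function. The gradient bound gives
$$\iint\psi\, e^\varepsilon v^\varepsilon=\iint\psi\,(e^\varepsilon*\varrho_r)v^\varepsilon+O(r+\varepsilon).$$
For fixed $r$, identity (1) bounds $e^\varepsilon*\varrho_r$ in $W^{1,1}_{\rm loc}$ in space-time, so this factor converges strongly. Letting $\varepsilon\to0$ and then $r\to0$ yields $\overline{E_\eta\phi}=\overline{E_\eta}\,\overline\phi$, which is (3).

Now take $\eta=\frac12(\cdot-B)_+^2$, and normalize $E_\eta$ to vanish on $(-\infty,b^*]$. It is strictly increasing beyond $b^*$. The integrand in (3) is then nonnegative, and it is positive if $z\ne z'$ and $\max\{z,z'\}>b^*$. So if $\nu$ charges $(b^*,\infty)$, it is a Dirac mass. Symmetry gives (4).

(c) Let $\mathcal T$ consist of the times at which (4) holds a.e. and which are Lebesgue points of $t\mapsto\overline F(t)\in L^1(\Omega)$ for every continuous $F$. This set has full measure, since a countable dense family of $F$ suffices. Testing (1) and passing to the limit gives (5).

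For the quadratic $\eta$ just used, (4) gives $\overline{\eta(\phi)}=h_+^2/2$. Since $\phi'>0$ on $[b^*,\infty)$, it also gives $ch_+^2\le\overline{E_\eta}\le Ch_+^2$. For (V) we have $\mu_\eta^\varepsilon\ge|\nabla(v^\varepsilon-B)_+|^2$. For (L), each bracket in the dissipation is at least half the squared increment of $(v^\varepsilon-B)_+$. In both cases lower semicontinuity yields
$$\partial_t\overline{E_\eta}+|\nabla h_+|^2\le\operatorname{div}(h_+\nabla h_+).$$
Test with $w\xi^2$, and use Young's inequality and the boundedness of $\overline{E_\eta}$. This proves (6) for $h_+$, and symmetry gives it for $h_-$. ∎

## 3. Projection onto a thickened fold

For small $\delta>0$, write
$$\{\phi>B-\delta^2\}=(a_1,a_2)\cup(a_3,\infty),\qquad a_1<a<a_2<b<a_3<b^*.$$
Both $a-a_1$ and $a_2-a$ are asymptotic to $\delta\sqrt{2/|\phi''(a)|}$, whereas $b^*-a_3\le C\delta^2$. Put $\ell_\delta=a_2-a_1$, and define the normalized projection
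$$p_\delta(z)=\frac{\min\{\max\{z,a_1\},a_2\}-a_1}{\ell_\delta}.$$
Then $\overline{p_\delta}\to X$ pointwise as $\delta\to0$. For small $\delta$, we have $p_\delta\ge1/3$ on $[a,\infty)$.

The entropies belonging to $\eta=(\cdot-B+\delta^2)_+$ and $\eta=(\cdot-B)_+$ are
$$E_\delta=\ell_\delta p_\delta+(z-a_3)_++\kappa(\phi-B+\delta^2)_+,\qquad E_0=(z-b^*)_++\kappa(\phi-B)_+.$$
On the bounded range of the solutions,
$$0\le E_\delta-E_0-\ell_\delta p_\delta\le C\delta^2,\qquad0\le E_0\le C(\phi-B)_+. \tag{7}$$
We denote the symmetric objects at the fold $b$ by $\tilde p_\delta,\tilde\ell_\delta,\tilde E_\delta,\tilde E_0$. Thus $\tilde p_\delta$ decreases from $1$ to $0$ near $b$, and $\overline{\tilde p_\delta}\to Y$.

**Scales.** Let $R$ be a small negative power of $3$. Set
$$\rho=R^K,\qquad\delta=\rho^3,$$
where the integer $K\ge2$ will be fixed in §6. A *big cube* is a closed cube of the grid $R\mathbb Z^n$ contained in $\Omega$. Its triadic subcubes of side $\rho$ are the *small cubes*. For any cube $Q$, let $Q^c$ be its central triadic child.

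For each small cube $q$, let $\zeta_q$ be a smooth probability density supported in $q^c$, obtained by translating and dilating one fixed density. Define
$$X_q(t)=\int\overline{p_\delta}(x,t)\zeta_q(x)\,dx,\qquad Y_q(t)=\int\overline{\tilde p_\delta}(x,t)\zeta_q(x)\,dx.$$
Regard these as functions of $x$ that are constant on each $q$. The averaging operators are uniformly bounded on $L^1$, and converge locally uniformly to the identity on continuous functions. Hence, for each $t\in\mathcal T$,
$$X_q(t)\to X(t),\qquad Y_q(t)\to Y(t)\qquad\text{in }L^1_{\rm loc}(\Omega)\text{ as }R\to0. \tag{8}$$

**Lemma 4.** Let $s,t\in\mathcal T$ with $\rho^2<s<t\le T$. If
$$\int_{s-\rho^2}^t\int_qh_+^2\le\rho^{12}|q|,$$
then $X_q(t)\le X_q(s)+C\rho$. The same holds with $(h_-,Y_q)$ in place of $(h_+,X_q)$.

*Proof.* Apply (6) on $(s-\rho^2,s)$, with $w$ rising linearly from $0$ to $1$, and with $\xi$ supported in $q$ and equal to $1$ on $q^c$. This gives $\int h_+(s)\zeta_q\le C\rho^5$.

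By (4), $\overline{(\phi-B)_+}=h_+$. Therefore (5), (7) and Cauchy–Schwarz give
$$\ell_\delta\big(X_q(t)-X_q(s)\big)\le C\delta^2+C\int h_+(s)\zeta_q+\frac{C}{\rho^2|q|}\int_s^t\!\!\int_q(\delta^2+h_+)\le C\rho^4.$$
Divide by $\ell_\delta\ge c\rho^3$. ∎

## 4. A multiscale estimate

The next lemma is independent of the equation. It is in the spirit of dimension bounds for mean porous sets [KR]. For functions $f,g$ on a cube $Q$ of side $r_Q$, put
$$f_Q=\Big(\frac1{|Q|}\int_Qf^2\Big)^{1/2},\qquad g_Q=r_Q\Big(\frac1{|Q|}\int_Qg^2\Big)^{1/2}.$$
Let $\mathbb E_j^Q$ denote the average over the triadic subcubes $q\subset Q$ of side $3^{-j}r_Q$. Then
$$\mathbb E_j^Qf_q^2=f_Q^2,\qquad\mathbb E_j^Qg_q\le3^{-j}g_Q. \tag{9}$$

**Lemma 5.** For any $\Lambda,M\ge1$ there are $\gamma\in(0,1)$ and $C$, depending only on $n,\Lambda,M$, with the following property. Let $f\in H^1(Q_0)$ be positive, with $|\nabla f|\le g\in L^2(Q_0)$. Suppose that
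$$g_{Q^c}\le\Lambda f_Q\quad\text{for every triadic cube }Q\subseteq Q_0. \tag{10}$$
Then for all $j\ge0$,
$$\mathbb E_j^{Q_0}\big[f_q^\gamma\min\{1,g_q/f_q\}\big]\le C\,3^{-M\gamma j}f_{Q_0}^\gamma.$$

*Proof.* By Poincaré's inequality, $|f_q-f_Q|\le C_ng_Q$ for each child $q$ of $Q$. Fix $\sigma\in(0,1]$ with $C_n\sigma\le1/2$, and define
$$\Phi(Q)=f_Q^\gamma\min\{1,g_Q/(\sigma f_Q)\}.$$
We choose $\theta\in(0,1)$, then an integer $J$, and finally $\gamma$, so that every $Q$ satisfies
$$\mathbb E_k^Q\Phi\le3^{-M\gamma k}\Phi(Q)\qquad\text{for }k=1\text{ or for }k=J. \tag{11}$$

*Case 1: $g_Q\le\sigma f_Q$.* Every child has $f_q\ge f_Q/2$. By (9),
$$\mathbb E_1^Q\Phi\le2\sigma^{-1}f_Q^{\gamma-1}\,\mathbb E_1^Qg_q\le\tfrac23\Phi(Q).$$
This gives (11) with $k=1$ when $\gamma$ is small.

In the remaining cases $g_Q>\sigma f_Q$, so $\Phi(Q)=f_Q^\gamma$.

*Case 2: $f_{Q^c}\le\theta f_Q$.* Every child has $f_q\le3^{n/2}f_Q$, so
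$$\mathbb E_1^Q\Phi\le\big[3^{-n}\theta^\gamma+(1-3^{-n})3^{n\gamma/2}\big]\Phi(Q).$$
The bracket equals $1$ at $\gamma=0$. Fix $\theta$ so small that its derivative there is less than $-M\log3$. Then (11) holds with $k=1$ for all small $\gamma$.

*Case 3: $F:=f_{Q^c}>\theta f_Q$.* By (10), $g_{Q^c}\le\Lambda F/\theta$. The Sobolev and Jensen inequalities give an exponent $m>2$ such that
$$\mathbb E_{J-1}^{Q^c}f_q^m\le C(n,\Lambda,\theta)F^m\quad\text{for every }J.$$
Also $\mathbb E_{J-1}^{Q^c}f_q^2=F^2$. By Hölder's inequality, a fraction at least $\pi_0>0$ of these cubes have $f_q\ge F/2$, where $\pi_0$ does not depend on $J$. Using (9), we can fix $J$ so large that
$$\mathbb E_{J-1}^{Q^c}\min\{1,g_q/(\sigma f_q)\}\le1-\pi_0+\frac{2\cdot3^{1-J}\Lambda}{\sigma\theta}\le1-\frac{\pi_0}2.$$
Since $f_q\le3^{nJ/2}f_Q$ in generation $J$,
$$\mathbb E_J^Q\Phi\le3^{nJ\gamma/2}\big(1-3^{-n}\pi_0/2\big)\Phi(Q).$$
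This gives (11) with $k=J$ when $\gamma$ is small.

We now prove $\mathbb E_j^Q\Phi\le3^{M\gamma(J-j)}\Phi(Q)$ for all $Q$, by induction on $j$. It is clear for $j=0$. If $j\ge k$, with $k$ as in (11), apply the induction hypothesis to the descendants of generation $k$, and then use (11). The only other possibility is Case 3 with $j<J$. There Jensen's inequality gives $\mathbb E_j^Q\Phi\le f_Q^\gamma=\Phi(Q)$. Since $\sigma\le1$, the lemma follows. ∎

We deduce that mass hardly crosses the fold $a$ upwards near the zero set of $h_+$.

**Proposition 6.** There is $\gamma\in(0,1)$, independent of $K$, such that the following holds for all sufficiently small $R$. Let $Q_0$ be a big cube, and let $s,t\in\mathcal T$ with $2R<s<t\le T$. Suppose that numbers $m_q\ge0$, indexed by the small cubes $q\subset Q_0$, satisfy
$$|\{x\in q:h_+(x,\tau)=0\}|\ge m_q|q|\quad\text{for a.e. }\tau\in(s-2R,t). \tag{12}$$
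Then
$$\sum_{q\subset Q_0}|q|\min\{m_q,(X_q(t)-X_q(s))_+\}\le C\rho^\gamma|Q_0|.$$
The same holds with $(h_-,Y_q)$ in place of $(h_+,X_q)$.

*Proof.* Let $w(\tau)=\min\{1,e^{(\tau-s+R)/R^2}\}$. Then $w(s-2R)=e^{-1/R}$, $w=1$ on $[s-R,t]$, and $0\le w'\le R^{-2}w$. Define
$$f(x)^2=e^{-1/R}+\int_{s-2R}^th_+^2w\,d\tau,\qquad g(x)^2=\int_{s-2R}^t|\nabla h_+|^2w\,d\tau.$$
By Cauchy–Schwarz, $|\nabla f|\le g$. Also $f_{Q_0}\le C$.

For a triadic cube $Q\subseteq Q_0$, apply (6) with $\xi$ supported in $Q$ and equal to $1$ on $Q^c$. Since $r_Q\le R$, we obtain $\int_{Q^c}g^2\le Cr_Q^{-2}\int_Qf^2$. This is (10), with $\Lambda$ independent of $R$ and $K$.

Apply Lemma 5 with $M=14$. The small cubes belong to the generation $j$ with $3^{-j}=\rho/R\le\rho^{1/2}$. Hence
$$\sum_{q:\,f_q>\rho^6}|q|\min\{1,g_q/f_q\}\le C\rho^{-6\gamma}\rho^{7\gamma}|Q_0|=C\rho^\gamma|Q_0|. \tag{13}$$

If $f_q\le\rho^6$, then Lemma 4 gives $X_q(t)-X_q(s)\le C\rho$.

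Suppose instead that $f_q>\rho^6$. By (12) and Poincaré's inequality,
$$m_q\int_qh_+(\tau)^2\le C\rho^2\int_q|\nabla h_+(\tau)|^2\quad\text{for a.e. }\tau\in(s-2R,t).$$
Integrating against $w$ gives $m_q(f_q^2-e^{-1/R})\le Cg_q^2$. For small $R$ we have $e^{-1/R}\le\rho^{12}/2$. As $m_q\le1$, it follows that $m_q\le C\min\{1,g_q/f_q\}$. Now use (13). ∎

## 5. The two thresholds separate

Write $\mathcal C_r(x,t)=\mathbb B_r(x)\times(t-r^2,t)$, where $\mathbb B_r(x)$ is the ball of radius $r$ about $x$.

**Lemma 7.** For a.e. $x\in\Omega$, and for all $N$ and all $t_0>0$,
$$\sup_{t\ge t_0}\ \min_\pm\iint_{\mathcal C_r(x,t)}h_\pm^2=O(r^N)\qquad\text{as }r\to0.$$

*Proof.* **Step 1.** We claim that for every $\theta>0$ there is $e_0>0$ with the following property. If $\mathcal C_r\subset\Omega\times(0,\infty)$ and $r^{-n}\iint_{\mathcal C_r}|\nabla v|^2\le e_0$, then
$$\iint_{\mathcal C_{r/2}}h_\pm^2\le\theta\iint_{\mathcal C_r}h_\pm^2\quad\text{for at least one sign.} \tag{14}$$

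We first record a decomposition of $U=\overline W$. Choose $\beta>0$ so small that $d(z)=z-\beta\phi(z)$ is increasing on $[a_*,b^*]$. Extend $d$ continuously by constants outside this interval. Then $W=d+\psi\circ\phi$, where $\psi$ is locally Lipschitz and is linear on $[A,B]$. By (4),
$$U=\overline d+\psi(v),\qquad\operatorname{osc}d=b^*-a_*-\beta(B-A)<W(b^*)-W(a_*). \tag{15}$$

Suppose the claim fails. Parabolic rescaling preserves (4), (6) and $\partial_tU=\Delta v$. We obtain uniformly bounded $U_j,v_j$ on $\mathcal C_1$, with $\nabla v_j\to0$ in $L^2$, for which (14) fails for both signs. In particular, we may define
$$H_j^\pm=h_{\pm,j}/\|h_{\pm,j}\|_{L^2(\mathcal C_1)}.$$

We now work on $\mathcal C_{1/2}$ and pass to subsequences. By (6), $H_j^\pm$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$, and hence in $L^m$ for some $m>2$. Its squared $L^2$ norm exceeds $\theta$, so its $L^1$ norm is bounded below. Therefore the weak limits $H^\pm\ge0$ in $L^2_tH^1_x$ are both nonzero.

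Since $\partial_tU_j=\Delta v_j\to0$ in $L^2_tH^{-1}_x$, the Aubin–Lions lemma gives $U_j\to U_\infty$ strongly in $L^2_tH^{-1}_x$. The limit is bounded and independent of $t$. By (4),
$$H_j^+\,(U_j-W(b^*))\ge0,\qquad H_j^-\,(W(a_*)-U_j)\ge0.$$
These inequalities pass to the limit against nonnegative test functions. Thus $U_\infty\ge W(b^*)$ on a set of positive measure, and $U_\infty\le W(a_*)$ on another.

On the other hand, the weak limit of $\psi(v_j)$ is independent of $x$. By (15), the essential oscillation of $U_\infty$ is at most $\operatorname{osc}d<W(b^*)-W(a_*)$. This contradiction proves the claim.

**Step 2.** For $k\in\mathbb N$, let $F_k(x)=\int_0^\infty|\nabla v|^21_{\{|\nabla v|^2>k\}}\,dt$. Almost every $x$ is a Lebesgue point of all $F_k$ and satisfies $F_k(x)\to0$. For such $x$, the bound
$$r^{-n}\iint_{\mathcal C_r(x,t)}|\nabla v|^2\le Ckr^2+r^{-n}\int_{\mathbb B_r(x)}F_k$$
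shows that the left side tends to $0$ as $r\to0$, uniformly in $t\ge t_0$.

Put $\Pi(r)=\iint_{\mathcal C_r}h_+^2\cdot\iint_{\mathcal C_r}h_-^2$. For every $\theta>0$, Step 1 gives $\Pi(r/2)\le\theta\,\Pi(r)$ for all small $r$, uniformly in $t\ge t_0$. Take $\theta=4^{-N}$ and iterate. This yields $\Pi(r)=O(r^{2N})$. ∎

## 6. Proof of Theorem 2

**Part 1.** Fix an integer $K\ge2$ with $K\gamma>1$, where $\gamma$ is from Proposition 6. Fix $s<t$ in $\mathcal T$. For small $R$, choose times $s=t_0<\dots<t_k=t$ in $\mathcal T$ with $t_i-t_{i-1}\le R$ and $k\le C/R$. Call a big cube $Q$ *good* if
$$\min_\pm\int_{t_i-4R}^{t_i}\int_Qh_\pm^2\le\rho^{n+12}\qquad\text{for every }i. \tag{16}$$
Apply Lemma 7 with $r=2\sqrt R$. Since $\rho$ is a fixed power of $R$, almost every $x$ lies in a good cube for all sufficiently small $R$.

Fix a good cube $Q$ and an index $i\ge1$. By symmetry, assume that $h_-$ attains the minimum in (16). For each small cube $q\subset Q$, Lemma 4 gives
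$$Y_q(t_i)\le Y_q(\tau)+C_1\rho\qquad\text{for all }\tau\in\mathcal T\cap(t_i-3R,t_i). \tag{17}$$
By (4), $\overline{\tilde p_\delta}=0$ wherever $h_+>0$. Therefore
$$Y_q(\tau)\le C_2\,|\{x\in q:h_+(x,\tau)=0\}|/|q|.$$
It follows that (12) holds on $(t_{i-1}-2R,t_i)$ with $m_q=(Y_q(t_i)-C_1\rho)_+/C_2$.

Both choices of $\Theta$ are nondecreasing and $1$-Lipschitz in each variable, and satisfy $0\le\Theta(X,Y)\le\min\{X,Y\}$ on $[0,1]^2$. Write $\Theta_q=\Theta(X_q,Y_q)$. Changing one variable at a time and using (17), we get
$$\begin{aligned}\Theta_q(t_i)-\Theta_q(t_{i-1})&\le\min\{Y_q(t_i),(X_q(t_i)-X_q(t_{i-1}))_+\}+C_1\rho\\&\le C\min\{m_q,(X_q(t_i)-X_q(t_{i-1}))_+\}+C\rho.\end{aligned}$$
Apply Proposition 6 and sum over $i$. For every good cube,
$$\sum_{q\subset Q}|q|\,\big(\Theta_q(t)-\Theta_q(s)\big)_+\le CR^{-1}\rho^\gamma|Q|=CR^{K\gamma-1}|Q|.$$
The part of $\Omega$ not covered by good cubes has measure tending to zero. Letting $R\to0$ and using (8) proves Part 1.

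**Part 2.** Fix a small $\delta$, now unrelated to $R$. Inequality (5) with $s=0$ gives
$$\limsup_{\mathcal T\ni t\to0}\int\overline{E_\delta}(t)\zeta\le\int E_\delta(u_0)\zeta.$$
By boundedness and density, this extends to all $0\le\zeta\in L^1(\Omega)$. For $\zeta=1_{\{u_0\le a_1\}}$ the right side vanishes. Moreover, $X\le3\overline{E_\delta}/\ell_\delta$, and $a_1\uparrow a$ as $\delta\to0$. Together with symmetry, this yields
$$\int_{\{u_0<a\}}X(t)+\int_{\{u_0>b\}}Y(t)\longrightarrow0\qquad\text{as }\mathcal T\ni t\to0. \tag{18}$$

By Part 1, $\min\{X,Y\}=0$ a.e. on $\{u_0\notin[a,b]\}\times(0,\infty)$. At such points $\nu$ is carried by one stable phase, on which $W$ and $\phi$ are both strictly increasing. Identity (3) with $\eta(y)=y$, for which $E_\eta=W$, forces $\nu$ to be a Dirac mass. ∎

## 7. Proof of Theorem 1

### Convergence and Part 1

By Theorem 2, $\nu=\delta_u$ with $u\notin[a,b]$ a.e. A bounded sequence with a Dirac Young measure converges strongly. Hence $u^\varepsilon\to u$ and $v^\varepsilon\to\phi(u)$. Passing to the limit in the weak formulation, and using (2), proves Part 1. Note that now $X=\chi$ and $Y=1-\chi$.

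### Part 2

We write $\chi$ as a function of three entropy variables, and then mollify those variables.

Put $U=W(u)$, and fix $a_*<z_1<z_2<z_3<z_4<a$. Let $\langle\cdot\rangle$ denote standard spatial mollification on $\mathbb B_r(x)\subset\Omega$. The function $U$ is bounded, and $W$ is strictly increasing on $(-\infty,a]$. So there is $\lambda\in(0,1/9)$, independent of $r$, such that whenever $\langle\chi\rangle\le9\lambda$,
$$\begin{aligned}\langle U\rangle\ge W(z_2)&\ \Longrightarrow\ \langle1_{\{z_1\le u<a\}}\rangle\ge\lambda,\\ \langle U\rangle\le W(z_3)&\ \Longrightarrow\ \langle1_{\{u\le z_4\}}\rangle\ge\lambda.\end{aligned} \tag{19}$$

Fix a small $\delta$ with $k_-:=A+\delta^2<\phi(z_1)$ and $k_+:=B-\delta^2>\phi(z_4)$. Define
$$P^+=E_\delta(u)/\ell_\delta,\qquad P^-=1-\big(\tilde E_\delta(u)-\tilde E_0(u)\big)/\tilde\ell_\delta.$$
If $\delta$ is small enough, the formulas of §3 and the symmetric version of (7) give
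$$\tfrac13\chi-\lambda\le P^-\le\chi\le P^+,\qquad P^+=\chi\text{ on }\{v\le k_+\},\qquad P^-=\chi\text{ on }\{v\ge k_-\}. \tag{20}$$
By (2), $\partial_tP^\pm=\Delta F^\pm+\mu^\pm$, where $\mu^\pm$ are finite signed measures and $F^\pm$ are bounded. Moreover, $F^+=0$ on $\{v\le k_+\}$ and $F^-=0$ on $\{v\ge k_-\}$.

Choose smooth nondecreasing functions $\omega,\vartheta:\mathbb R\to[0,1]$, where $\omega$ rises from $0$ to $1$ on $[W(z_2),W(z_3)]$ and $\vartheta$ rises from $0$ to $1$ on $[\lambda,2\lambda]$. Set
$$\Xi(U,P^-,P^+)=\omega(U)\vartheta(P^-)+(1-\omega(U))\vartheta(P^+).$$
We check that $\Xi(U,P^-,P^+)=\chi$. If $\chi=1$, then $P^\pm\ge2\lambda$. If $\chi=0$, then $P^-\le0$; if in addition $\omega(U)<1$, then $u<z_3$ and so $P^+=0$. Consequently,
$$\chi_r:=\Xi(\langle U\rangle,\langle P^-\rangle,\langle P^+\rangle)\to\chi\quad\text{in }L^1_{\rm loc}\text{ as }r\to0.$$

The chain rule for BV functions of $t$ gives
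$$|\partial_t\chi_r|\le|I_1|+|I_2|+|I_3|+C\langle|\mu^-|+|\mu^+|\rangle,$$
where
$$\begin{aligned}I_1&=\omega(\langle U\rangle)\,\vartheta'(\langle P^-\rangle)\,\Delta\langle F^-\rangle,\\ I_2&=(1-\omega(\langle U\rangle))\,\vartheta'(\langle P^+\rangle)\,\Delta\langle F^+\rangle,\\ I_3&=\omega'(\langle U\rangle)\big(\vartheta(\langle P^-\rangle)-\vartheta(\langle P^+\rangle)\big)\,\Delta\langle v\rangle.\end{aligned}$$
All three terms vanish if $\langle P^-\rangle\ge2\lambda$. Otherwise (20) gives $\langle\chi\rangle\le9\lambda$, so (19) applies. Put $D=r^{-n}\int_{\mathbb B_r(x)}|\nabla v|^2$.

- If $I_1\ne0$, then $\langle U\rangle\ge W(z_2)$. Thus $v\ge\phi(z_1)>k_-$ on a fixed fraction of the ball. By Poincaré's inequality, $\{v<k_-\}$ has relative measure at most $Cr^2D$. Hence $|I_1|\le CD$.
- If $I_2\ne0$, then $\langle U\rangle\le W(z_3)$. In the same way, $\{v>k_+\}$ has relative measure at most $Cr^2D$. Hence $|I_2|\le CD$.
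- If $I_3\ne0$, both measure bounds hold. By (20), $\langle P^+-P^-\rangle\le Cr^2D$. Since $|\Delta\langle v\rangle|\le Cr^{-2}$, we get $|I_3|\le CD$.

Thus the total mass of $|\partial_t\chi_r|$ is bounded independently of $r$. By lower semicontinuity, $\partial_t\chi$ is a finite measure. By slicing, for a.e. $x$ the $\{0,1\}$-valued function $\chi(x,\cdot)$ has finitely many jumps. We take it to be left-continuous.

### Part 3

Let $I\subset(0,\infty)$ be an open interval with rational endpoints, and put
$$Z=\{x:h_+(x,\cdot)=0\text{ a.e. on }I\}.$$
For $s<t$ in $\mathcal T\cap I$, apply Proposition 6 with $m_q=|Z\cap q|/|q|$, and let $R\to0$. By (8), $\chi(\cdot,t)\le\chi(\cdot,s)$ a.e. on $Z$.

Using Fubini's theorem, symmetry and (18), we conclude that for a.e. $x$:

- $\chi(x,\cdot)$ is nonincreasing on every open interval on which $v(x,\cdot)\le B$ a.e.;
- $\chi(x,\cdot)$ is nondecreasing on every open interval on which $v(x,\cdot)\ge A$ a.e.;
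- $\chi(x,0+)=1_{\{u_0(x)>b\}}$.

Also, $\chi=1$ a.e. on $\{v>B\}$ and $\chi=0$ a.e. on $\{v<A\}$. By left-continuity, $\chi(x,t_+)=1$ if $t_+>0$, and $\chi(x,t_-)=0$ if $t_->0$. In particular, $t_+=t_->0$ is impossible.

If $t_+>t_-$, then $\chi(x,\cdot)$ is nondecreasing on $(t_-,t]$, so $\chi(x,t)=1$. The case $t_->t_+$ is symmetric. If $t_+=t_-=0$, then $\chi(x,\cdot)$ is constant on $(0,t]$ and equals its initial value. ∎
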